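\documentclass{amsart}
\usepackage{amsmath, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\D}{\nabla}

\begin{document}

\title{Ancient Solutions to the Porous Medium Equation on $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonnegative ancient solution of $u_t=\Delta u^m$, $m>1$, on
$\R^n$ depends on only one space variable as soon as it is bounded on some
backward cone $|x|\le\delta|t|$. No monotonicity, flatness or growth at
spatial infinity is assumed. If in addition the pressure grows at most
linearly, the solution is a constant, a planar travelling wave, or the head-on
collision of two such waves. In particular there are no conical fronts, and
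every self-similar hole, radial or not, closes with infinite speed when
$n\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

We study \emph{ancient} solutions of the porous medium equation
\begin{equation}\label{pme}
\frac{\partial u}{\partial t}=\Delta u^m\qquad\text{on }\R^n\times(-\infty,T),
\end{equation}
where $m>1$ and $n\ge1$. A solution is always a continuous function $u\ge0$
which satisfies the equation in the sense of distributions. One thinks of $u$
as the density of a gas in a porous medium. With $\gamma=m-1$, the
\emph{pressure} $v=\frac m\gamma u^\gamma$ satisfies
$$v_t=\gamma v\Delta v+|\D v|^2\qquad\text{in }\{u>0\}.$$
Ancient solutions are the limits obtained by magnifying a solution near a point
of its free boundary, for instance where a hole in the support closes
\cite{AG,AA,AABL}. The general theory is presented in \cite{V}.

The simplest examples are the planar waves $U_{a,c}(x\cdot\nu+ct)$, with
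$|\nu|=1$, $a\ge0$ and $c>0$. Here $U=U_{a,c}\ge a$ is the solution on $\R$ of
\begin{equation}\label{wave}
(U^m)'=c\,(U-a),\qquad U(0)=a+1 .
\end{equation}
When $a=0$ the pressure of the wave has the form $c\,(x\cdot\nu+ct-b)_+$.

For the heat equation, planar waves can be superposed freely, and all positive
ancient solutions arise in this way \cite{W,LZ}. For the Fisher--KPP equation,
Hamel and Nadirashvili \cite{HN} obtained an infinite-dimensional family of
solutions by a nonlinear superposition of waves. The purpose of this paper is
to answer the corresponding question for \eqref{pme}: which ancient solutions
describe the invasion of a bounded state by fronts that come in from infinity
with positive speed? We express this by the condition
\begin{equation}\label{cone}
\limsup_{t\to-\infty}\ \sup_{|x|\le\delta|t|}u(x,t)<\infty
\qquad\text{for some }\delta>0 .
\end{equation}
For the explicit classification we will also ask that
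\begin{equation}\label{lin}
v(x,t_0)\le C\,(1+|x|)\qquad\text{for some }t_0<T,\ C<\infty .
\end{equation}
Our results are the following.

\begin{thm}\label{thm1}
Let $u$ be a solution of \eqref{pme} which satisfies \eqref{cone}. Then there
is a unit vector $\nu$ such that $u$ depends only on $x\cdot\nu$ and $t$.
\end{thm}

\begin{thm}\label{thm2}
Let $u$ be a solution of \eqref{pme} which satisfies \eqref{cone} and
\eqref{lin}. Then, up to a translation in space and time, $u$ is a constant,
a planar wave $U_{a,c}(x\cdot\nu+ct)$, or a collision
$u_{a,c_+,c_-}(x\cdot\nu,t)$ with $a\ge0$ and $c_\pm>0$.
\end{thm}

The collision $u_{a,c_+,c_-}$ is the eternal solution on the line which is
constructed in Lemma \ref{lem-exist}. It emerges at $t=-\infty$ from
$U_{a,c_+}(x+c_+t)+U_{a,c_-}(-x+c_-t)-a$.

\begin{cor}\label{cor}
Let $u$ be a solution of \eqref{pme}.
\begin{enumerate}[(a)]
\item If $u=\phi(x+te)$, where $e\ne0$ and $\phi$ is bounded on an open cone
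containing $-e$, then $\phi$ is a function of one variable.
\item If $n\ge2$ and $v=|t|^{2\beta-1}F(x/|t|^\beta)$ for $t<0$, where
$\{F=0\}$ is a bounded neighborhood of the origin, then $\beta<1$.
\item If at one point $x_0$ the function $u(x_0,t)$ converges exponentially
fast to a positive limit as $t\to-\infty$, then $u$ depends on only one space
variable.
\end{enumerate}
\end{cor}

The closest earlier results that we know come from free boundary regularity,
and they assume that a preferred direction is given. Caffarelli and Wolanski
\cite{CW} treat solutions which are Lipschitz, nondegenerate and monotone in a
cone of directions. Kienzler, Koch and V\'azquez \cite{KKV} treat solutions
which are trapped between two nearby translates of one planar wave. The
Liouville theorems derived from gradient estimates, such as those in \cite{X},
use a growth restriction to conclude that $u$ is constant. In Theorem
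\ref{thm1} the direction is part of the conclusion, and nothing is assumed
outside a cone of arbitrarily small aperture. In the radial case, (b) is a
well known property of the solution of Aronson and Graveleau \cite{AG}.
Nonradial self-similar holes were constructed in \cite{AA}.

We add some comments on the hypotheses and on the proof.

\smallskip
\noindent{\bf Remarks:}
\begin{enumerate}[(i)]
\item Theorem \ref{thm1} is false for $m=1$. If $\mu$ is any finite measure
with compact support in $\{|k|\ge\delta\}$, then
$\int e^{k\cdot x+|k|^2t}\,d\mu(k)$ satisfies \eqref{cone}. Thus the rigidity
in (c) cannot be seen by linearizing \eqref{pme} at a positive constant.

\item The cone cannot be replaced by a paraboloid. With
$\beta=1/(n\gamma+2)$, the radial pressure
$v=\frac{\beta}{2|t|}(|x|^2-|t|^{2\beta})_+$ is bounded on
$|x|\le|t|^{1/2}$. Nor can \eqref{cone} be replaced by \eqref{lin}, since for
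$n\ge2$ the solution in \cite{AG} satisfies \eqref{lin}.

\item We do not classify the solutions which violate \eqref{cone}, nor the
one-dimensional solutions which violate \eqref{lin}.

\item We work with the time integral $W$ of $u^m$, as Duvaut \cite{Du} did for
the Stefan problem. All first derivatives of $W$ solve the same linear
equation, and an explicit supersolution of that equation yields a monotone
quantity. The principle that an approximate inequality between such functions
improves at smaller scales is familiar from the obstacle problem \cite{C} and
from the proof of the boundary Harnack inequality by De Silva and Savin
\cite{DeS}. No regularity of the free boundary is used.
\end{enumerate}

\section{A priori estimates}\label{sec2}

In this section we introduce $W$, estimate its gradient, and prove the
comparison lemma on which the rest of the paper is based. We use the following
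standard facts; see also \cite{V}.

\begin{enumerate}
\item[(P1)] Two solutions on $\R^n$ which agree at some time agree afterwards.
A solution on $\R^n\times[\tau,T)$ is, for $t>\tau$, a locally uniform limit of
bounded smooth solutions with positive infimum \cite{AC,BCP,DK}.
\item[(P2)] These smooth solutions satisfy the Aronson--B\'enilan inequality
$\Delta v\ge-k_0/(t-\tau)$, where $k_0=n/(n\gamma+2)$ \cite{AB}.
\item[(P3)] A solution bounded by $M$ on $B_2\times(-2,0]$ has, on
$B_1\times[-1,0]$, a modulus of continuity which depends only on $M,m,n$
\cite{DF}. Solutions are smooth where they are positive.
\item[(P4)] If $n=1$, initial data with Lipschitz pressure generate a solution
for all later times, and the Lipschitz constant of the pressure does not
increase \cite{BCP}, \cite[Chapter 15]{V}.
\end{enumerate}

After a translation in time we assume that $T>0$. We set
$$\sigma=\frac m{m-1}>1,\qquad w=u^m,\qquad
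\cL=\partial_t-\gamma v\Delta .$$
Then $\cL w=0$ in $\{u>0\}$, and $(\gamma v)^\sigma=m^\sigma w$.

The first lemma is obtained by integrating (P2) along segments, as in
\cite{AuB}, and sending the initial time to $-\infty$, as is done for the
logarithmic diffusion equation in \cite{DS}.

\begin{lem}\label{lem-harnack}
Every solution of \eqref{pme} satisfies
\begin{equation}\label{harnack}
v(y,s)\le v(x,t)+\frac{|x-y|^2}{4(t-s)},\qquad s<t .
\end{equation}
In particular $u$ is nondecreasing in $t$, it converges locally uniformly to a
constant $a\ge0$ as $t\to-\infty$, and
\begin{equation}\label{quad}
v(x,t)\le v(0,0)+\frac{|x|^2}{4|t|},\qquad t<0 .
\end{equation}
\end{lem}

\begin{proof}
Fix $\tau<s$ and consider a smooth solution as in (P2). At time $r$ it
satisfies $v_t\ge|\D v|^2-\gamma k_0v/(r-\tau)$. Along the segment from $(y,s)$
to $(x,t)$, which has velocity $\xi=(x-y)/(t-s)$, we therefore have
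$$\frac d{dr}\big[(r-\tau)^{\gamma k_0}v\big]
\ge-(t-\tau)^{\gamma k_0}\,\frac{|\xi|^2}4 .$$
Integration gives \eqref{harnack} with the factor
$\big(\frac{s-\tau}{t-\tau}\big)^{\gamma k_0}$ on the left. By (P1) the same
inequality holds for $u$, and we let $\tau\to-\infty$. The choice $x=y$ gives
the monotonicity. The choice $s=2t\to-\infty$ shows that the backward limit
does not depend on the point and is attained locally uniformly.
\end{proof}

For the rest of this section and in the next one, $u$ satisfies \eqref{cone}.

\begin{lem}\label{lem-decay}
After decreasing $\delta$, there are constants $C,\kappa>0$ such that
$$0\le u^m-a^m\le Ce^{\kappa t}\qquad\text{for }|x|\le2\delta|t|,\ t\le0 .$$
\end{lem}

\begin{proof}
Choose $M>0$ with $u\le M$ on $\Gamma=\{|x|\le\delta|t|,\ t\le0\}$, and let
$f=u^m-a^m$. We apply (P3) to $u(\rho x,s+\rho^2t)$ with $\rho=\delta|s|/2$.
Since $u(0,s)\to a$, we obtain for every $L$
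\begin{equation}\label{parab}
\sup_{|y|\le L\sqrt{|s|}}f(y,s)\to0\qquad\text{as }s\to-\infty .
\end{equation}
Let $d=mM^{m-1}$. At points of $\Gamma$ where $f>0$ we have
$\Delta f=u_t\ge0$, hence $f_t\le d\,\Delta f$. The function
$$E=\sum_{i=1}^n\big(e^{kx_i}+e^{-kx_i}\big)e^{dk^2t},\qquad
k=\frac{\delta}{d\sqrt n},$$
satisfies $E_t=d\,\Delta E$, and $E\ge1$ on $\partial\Gamma$. Hence
$g=(f-M^mE)_+$, extended by zero outside $\Gamma$, is a bounded continuous
subsolution of $g_t=d\,\Delta g$ on $\R^n\times(-\infty,0)$. It lies below the
solution of this heat equation with data $g(\cdot,s)$ at time $s$. By
\eqref{parab}, that solution tends to zero pointwise as $s\to-\infty$. So
$f\le M^mE$ in $\Gamma$. Finally, $E\le2n\,e^{dk^2t/2}$ for
$|x|\le\delta|t|/(2\sqrt n)$.
\end{proof}

We can now define the \emph{potential} of $u$ by
$$W(x,t)=\int_{-\infty}^t\big(u^m(x,s)-a^m\big)\,ds .$$
The integral converges locally uniformly. Integrating \eqref{pme} in time gives
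\begin{equation}\label{pot}
\Delta W=u-a,\qquad W_t=u^m-a^m .
\end{equation}
It follows that $W\in C^1$ and that $W$ is smooth in $\{u>0\}$. If $u(x,t)=0$,
then $a=0$ and $W(x,t)=0$ by monotonicity, and so $\D W(x,t)=0$ because
$W\ge0$. Differentiating \eqref{pot}, we find that every linear combination $h$
of $W_t,\partial_1W,\dots,\partial_nW$ with constant coefficients satisfies
\begin{equation}\label{linear}
\cL h=0\quad\text{in }\{u>0\},\qquad h=0\quad\text{on }\{u=0\}.
\end{equation}

\begin{lem}\label{lem-grad}
There are constants $C,\kappa>0$ such that, for $t\le-1$,
\begin{align}
W_t+|\D W|&\le\epsilon(t):=Ce^{\kappa t}&&\text{if }|x|\le\delta|t|,
\label{in}\\
|\D W|&\le C\,|x|^{2\sigma-1}|t|^{1-\sigma}&&\text{if }|x|\ge\delta|t|.
\label{out}
\end{align}
\end{lem}

\begin{proof}
By \eqref{pot} and the gradient estimate for the Poisson equation,
\begin{equation}\label{poisson}
|\D W(x,t)|\le C_n\Big(r^{-1}\sup_{B_r(x)}W(\cdot,t)
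+r\sup_{B_r(x)}\big(u(\cdot,t)-a\big)\Big).
\end{equation}
Taking $r=\delta$, and using Lemma \ref{lem-decay} and
$u-a\le(u^m-a^m)^{1/m}$, we get \eqref{in} with a smaller $\kappa$.

Now let $r=|x|\ge\delta|t|$ and $|y|\le2r$. For $-r/\delta\le s\le t$ we have
$r^2/|s|\ge\delta^2$, so \eqref{quad} gives $v(y,s)\le Cr^2/|s|$. For
$s\le-r/\delta$ we use Lemma \ref{lem-decay}. Hence
$$W(y,t)\le C+Cr^{2\sigma}|t|^{1-\sigma}\le C'r^{2\sigma}|t|^{1-\sigma},
\qquad u(y,t)\le C\,(r^2/|t|)^{\sigma-1},$$
and \eqref{out} follows from \eqref{poisson}.
\end{proof}

We will measure errors with the weight
$$\Psi(x,t)=\frac{|x|^{2\sigma}}{|t|^\sigma}.$$
The next lemma says that, as time increases, an error of size $\Psi$ is
converted into a bounded multiple of $w$.

\begin{lem}\label{lem-main}
There is a constant $K=K(m,n)>0$ with the following property. Let $h$ be as in
\eqref{linear}, let $\Omega$ be $\R^n$ or a half-space, and let $s<t_1\le-1$
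and $A,\mu,\eta\ge0$. Assume that
$$h\le Aw+\mu\Psi+\eta\quad\text{on }\Omega\times\{s\},\qquad
h\le\eta\quad\text{on }\partial\Omega\times[s,t_1].$$
Then, with $\theta=|t/s|^{\sigma-1}$,
$$h\le\big(A+(1-\theta)K\mu\big)\,w+\theta\mu\,\Psi+\eta
\qquad\text{on }\Omega\times[s,t_1].$$
\end{lem}

\begin{proof}
Let $b=2\sigma(2\sigma+n-2)$. We use $XY^{\sigma-1}\le X^\sigma+Y^\sigma$ with
$X=b\gamma|t|v$ and $Y=|x|^2$. This gives
$$\cL\Big(\frac{|x|^{2\sigma}}{|t|}\Big)
=\frac{Y^\sigma-XY^{\sigma-1}}{t^2}
\ge-\frac{X^\sigma}{t^2}=-(bm)^\sigma|t|^{\sigma-2}w .$$
On the other hand
$\cL(-|t|^{\sigma-1}w)=(\sigma-1)|t|^{\sigma-2}w$ in $\{u>0\}$. Therefore, with
$K=(bm)^\sigma/(\sigma-1)$, the function
$$B=\theta\Psi+(1-\theta)Kw
=Kw+|s|^{1-\sigma}\Big(\frac{|x|^{2\sigma}}{|t|}-K|t|^{\sigma-1}w\Big)$$
satisfies $\cL B\ge0$ in $\{u>0\}$. Also $B\ge0$ for $t\ge s$, and $B=\Psi$ at
$t=s$.

Thus $g=h-Aw-\mu B-\eta$ satisfies $\cL g\le0$ in $\{u>0\}$. It is nonpositive
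at time $s$, on $\partial\Omega$ and on $\{u=0\}$. By \eqref{quad} and Lemma
\ref{lem-grad}, we have $g\le C(1+|x|^2)^\sigma$ and $v\le C(1+|x|^2)$ for
$s\le t\le t_1$. For large $\Lambda$ the function
$Q=e^{\Lambda t}(1+|x|^2)^{\sigma+1}$ then satisfies $\cL Q>0$. If
$g-\alpha Q$ were positive somewhere for some $\alpha>0$, it would attain a
positive maximum at a point of $\{u>0\}$ with $x\in\Omega$ and $t>s$. This is
impossible, since $\cL(g-\alpha Q)<0$ there. Hence $g\le0$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

For $R>0$ consider the solution and its potential
$$u_R(x,t)=R^{1-\sigma}u(Rx,Rt),\qquad W_R(x,t)=R^{-1-\sigma}W(Rx,Rt).$$
The pressure of $u_R$ is $R^{-1}v(Rx,Rt)$. The functions $w$, $W_t$, $\D W$ and
$\Psi$ are all rescaled by the factor $R^{-\sigma}$, and $\Psi$ is invariant.

By \eqref{quad} and (P3), every sequence $R_k\to\infty$ has a subsequence along
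which $u_{R_k}$ converges, locally uniformly in $\{t<0\}$, to a solution
$\bar u$. We call $\bar u$ a \emph{blow-down} of $u$. By (P3), a translation of
$u$ in time does not change its blow-downs, so the results below apply whatever
the value of $T$.

A blow-down vanishes on $|x|\le\delta|t|$, so it satisfies \eqref{cone} with
$a=0$. We denote the associated functions by $\bar v,\bar w,\bar W$. By Lemma
\ref{lem-decay}, $W_{R_k}\to\bar W$ locally uniformly, and by \eqref{pot} the
first derivatives converge locally uniformly as well. Moreover, \eqref{out}
gives
\begin{equation}\label{tail}
|\D W_{R_k}|+|\D\bar W|\le\frac C{|x|}\,\Psi
\qquad\text{for }|x|\ge\delta,\ t=-1 .
\end{equation}

We first show that $u$ inherits the translation symmetries of its blow-downs.

\begin{lem}\label{lem-lift}
If some blow-down of $u$ is invariant under translations in the direction $e$
for $t\le-1$, then $u$ is invariant under these translations.
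\end{lem}

\begin{proof}
We have $\partial_e\bar W(\cdot,-1)=0$. By the local uniform convergence,
\eqref{tail} and \eqref{in}, there are numbers $\mu_k\to0$ such that
$$|\partial_eW|\le\mu_k\Psi+\epsilon(-R_k)\qquad\text{at time }-R_k .$$
Lemma \ref{lem-main} gives
$|\partial_eW|\le\mu_k(Kw+\Psi)+\epsilon(-R_k)$ for $-R_k\le t\le-1$. Letting
$k\to\infty$, we find $\partial_eW=0$ for $t\le-1$. The lemma follows from
\eqref{pot} and (P1).
\end{proof}

\begin{prop}\label{prop}
Let $\bar u\not\equiv0$ be a blow-down of $u$. Then there are a unit vector
$\nu$ and constants $c>0$, $b\in\R$ such that
$$\bar v=c\,(x\cdot\nu+ct-b)\qquad
\text{on }\{x\cdot\nu+ct>b,\ t\le-1\}.$$
\end{prop}

\begin{proof}
Call a pair $(A,\mu)\in[0,\infty)^2$ \emph{admissible} at time $t\le-1$ if
$$|\D W|\le Aw+\mu\Psi+\epsilon(t)\qquad\text{on }\R^n\times\{t\},$$
and let $\lambda(t)$ be the minimum of $A+2K\mu$ over all admissible pairs. By
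Lemma \ref{lem-grad}, $(0,C/\delta)$ is always admissible, so $\lambda$ is
bounded.

Let $(A_s,\mu_s)$ realize the minimum at time $s$, and let $s<t\le-1$. We apply
Lemma \ref{lem-main} to $h=\partial_eW$ for all unit vectors $e$. Since
$\epsilon(s)\le\epsilon(t)$, the pair $(A_s+(1-\theta)K\mu_s,\theta\mu_s)$ is
admissible at time $t$. This gives the monotonicity formula
\begin{equation}\label{mono}
\lambda(t)\le\lambda(s)-\big(1-|t/s|^{\sigma-1}\big)K\mu_s .
\end{equation}
Hence $\lambda(s)$ has a finite limit $\ell\ge0$ as $s\to-\infty$. Taking
$t=s/2$ in \eqref{mono}, we see that $\mu_s\to0$, and so $A_s\to\ell$.
Consequently
\begin{equation}\label{ineq}
|\D\bar W|\le\ell\,\bar w\qquad\text{on }\R^n\times(-\infty,0).
\end{equation}
Since $\Delta\bar W=\bar u\not\equiv0$, we have $\ell>0$.

\begin{claim}
Equality holds in \eqref{ineq} at some point $z=(x_0,-1)$ with $\bar w(z)>0$.
\end{claim}

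\noindent{\em Proof of Claim.}
Suppose not. We work at time $-1$. On the closed set
$$\Sigma=\{|x|\ge\delta,\ \bar w\ge\Psi/(4K)\}$$
the ratio $|\D\bar W|/\bar w$ is continuous and smaller than $\ell$. By
\eqref{tail} it tends to zero at infinity. It is therefore at most
$\ell-\alpha$ on $\Sigma$, for some $\alpha\in(0,\ell)$. Using \eqref{ineq}
outside $\Sigma$, we obtain
$$|\D\bar W|\le(\ell-\alpha)\,\bar w+\frac\alpha{4K}\,\Psi
\qquad\text{for }|x|\ge\delta .$$
By the local uniform convergence, \eqref{tail} and \eqref{in}, the pair
$(\ell-\alpha,\alpha/(3K))$ is admissible at time $-R_k$ for all large $k$.
Then $\lambda(-R_k)\le\ell-\alpha/3$, which contradicts the definition of
$\ell$ and proves the claim.

\smallskip
Let $\nu$ be the direction of $\D\bar W(z)$, and let $c=1/\ell$. The function
$\ell\bar w-\partial_\nu\bar W$ is nonnegative and vanishes at $z$. It also
satisfies the equation \eqref{linear} associated with $\bar u$. By the strong
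maximum principle it vanishes on the set $S$ of points which can be reached from
$z$ by a path in $\{\bar u>0\}$ along which $t$ does not increase. In view of
\eqref{ineq},
$$\D\bar W=\ell\,\bar w\,\nu\qquad\text{on }S .$$
The time slices of $S$ are open, so we may differentiate in $x$. The symmetry
of $\D^2\bar W$ shows that $\D\bar w=\bar u\,\D\bar v$ is parallel to $\nu$.
Taking the trace gives $\bar u=\ell\,\bar u\,\partial_\nu\bar v$. Thus
$\D\bar v=c\nu$ on $S$, and the pressure equation gives $\bar v_t=c^2$ there.

Choose $b$ so that $P=c\,(x\cdot\nu+ct-b)$ equals $\bar v$ at $z$. Consider the
segment from $z$ to any point of $\{P>0,\ t\le-1\}$. As long as $\bar v$ is
positive along this segment, the segment stays in $S$, and so $\bar v=P$ on it.
Since $P>0$ on the whole segment, $\bar v$ cannot vanish on it, and
$\bar v=P$ at its endpoint.
\end{proof}

\begin{lem}\label{lem-slab}
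If $u$ vanishes for $|x\cdot\nu|\ge C(1+|t|)$, where $\nu$ is a unit vector,
then $u\equiv0$.
\end{lem}

\begin{proof}
At time $-1$ a blow-down of $u$ is supported in a slab, which contains no
half-space. By Proposition \ref{prop} the blow-down is zero. By Lemma
\ref{lem-lift}, $u$ does not depend on $x$, and hence it vanishes.
\end{proof}

We can now finish the proof of Theorem \ref{thm1}. Let $\bar u$ be a blow-down
of $u$. If $\bar u\equiv0$, then $u$ is constant by Lemma \ref{lem-lift}.
Otherwise Proposition \ref{prop} gives
$$\bar u=p_1+u_1\qquad\text{for }t\le-1,$$
where $p_1$ is the planar wave with pressure $c\,(x\cdot\nu+ct-b)_+$, and
$u_1\ge0$ is continuous and vanishes on $\{p_1>0\}$. Since
$\bar u^m=p_1^m+u_1^m$, the function $u_1$ is again an ancient solution, and it
satisfies \eqref{cone}.

Let $\bar u_1$ be a blow-down of $u_1$. It vanishes on $\{x\cdot\nu+ct>0\}$. If
it is not zero, then in the same way $\bar u_1=p_2+u_2$ for $t\le-1$. Two
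disjoint half-spaces have opposite normals, so the wave $p_2$ has direction
$-\nu$. Then $u_2\equiv0$ by Lemma \ref{lem-slab}.

In both cases $\bar u_1$ depends only on $x\cdot\nu$ and $t$ for $t\le-1$. By
Lemma \ref{lem-lift} the same is true of $u_1$, and hence of $\bar u$ for
$t\le-1$. A second application of Lemma \ref{lem-lift} shows that it is true of
$u$. \qed

\section{Proofs of Theorem \ref{thm2} and Corollary \ref{cor}}

By Theorem \ref{thm1}, it suffices to prove Theorem \ref{thm2} for $n=1$, and
we may take $t_0=0$ in \eqref{lin}. The potential of the wave $U_{a,c}(x+ct)$
is $\Phi_{a,c}(x+ct)$, where
$$\Phi_{a,c}(y)=\frac1c\int_{-\infty}^y\big(U_{a,c}^m-a^m\big).$$
We also set $\Phi_{a,0}\equiv0$.

\begin{lem}\label{lem-asym}
Let $n=1$ and let $u$ satisfy \eqref{cone} and \eqref{lin}. There are
$c_\pm\ge0$ and $b_\pm\in\R$ such that, for all $x\in\R$ and $t\le-1$,
\begin{equation}\label{asym}
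\big|W(x,t)-\Phi_{a,c_+}(x+c_+t-b_+)-\Phi_{a,c_-}(-x+c_-t-b_-)\big|
\le Ce^{\kappa t}.
\end{equation}
\end{lem}

\begin{proof}
A blow-down $\bar u$ vanishes near $x=0$. Its restrictions to $x>0$ and to
$x<0$, extended by zero, are therefore solutions satisfying \eqref{cone}. We
blow them down along a common sequence. The sum $\hat u$ of the two limits is
again a blow-down of $u$, because the set of blow-downs is closed and invariant
under rescaling. By Proposition \ref{prop} and Lemma \ref{lem-slab}, on each
half-line and for $t\le-1$, $\hat u$ is either zero or a single wave with
$a=0$. Let $c_\pm$ be the speeds of these waves, with the value $0$ when there
is no wave. Then $\hat W_t=\pm c_\pm\hat W_x$ for $\pm x\ge0$ and $t=-1$.

We treat $x\ge0$, and write $c=c_+$ and $h=W_t-cW_x$. By \eqref{lin} and
monotonicity, $W_t\le C(1+|x|)^\sigma$ for $t\le0$. Hence \eqref{tail} also
holds for the time derivatives. As in Lemma \ref{lem-lift}, there are
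$R_k\to\infty$ and $\mu_k\to0$ with $|h|\le\mu_k\Psi+C\epsilon(-R_k)$ for
$x\ge0$ at time $-R_k$. By \eqref{in}, $|h(0,s)|\le C\epsilon(t)$ for $s\le t$.
We apply Lemma \ref{lem-main} with $\Omega=(0,\infty)$ and let $k\to\infty$.
This gives
\begin{equation}\label{transport}
|W_t-cW_x|\le Ce^{\kappa t}\qquad\text{for }x\ge0,\ t\le-1 .
\end{equation}

If $c=0$, it follows that $W\le Ce^{\kappa t}$ for $x\ge0$. Suppose that $c>0$.
Integrating \eqref{transport} along the lines $x+ct=y$, we find that
$W^s(y):=W(y-cs,s)$ converges locally uniformly on $\R$, as $s\to-\infty$, to a
function $\Phi$ with
$$|W(x,t)-\Phi(x+ct)|\le Ce^{\kappa t}\qquad\text{for }x\ge0,\ t\le-1 .$$
The function $\Phi$ is convex and nonnegative. It is not zero, since $\hat u$
is not zero for $x>0$. Taking $x=0$ gives $\Phi(ct)\le Ce^{\kappa t}$. So
$\Phi$ is nondecreasing, and $\Phi(x+ct)\le Ce^{\kappa t}$ for $x\le0$.

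By convexity the derivatives $(W^s)'$ are locally bounded. By \eqref{pot} and
\eqref{transport},
$$\big(a+(W^s)''\big)^m=a^m+c\,(W^s)'+o(1)$$
locally uniformly. Hence $W^s\to\Phi$ first in $C^1_{\rm loc}$ and then in
$C^2_{\rm loc}$, and $U=a+\Phi''$ satisfies $U^m=a^m+c\,\Phi'$. Thus
$(U^m)'=c\,(U-a)$, with $U\ge a$ and $U\not\equiv a$. It follows that $U$ is a
translate of $U_{a,c}$ and that $\Phi$ is the same translate of $\Phi_{a,c}$.
The same argument for $x\le0$ completes the proof.
\end{proof}

\begin{lem}\label{lem-exist}
For all $a\ge0$ and $c_\pm>0$ there is a solution $u_{a,c_+,c_-}$ on
$\R\times\R$, with backward limit $a$, which satisfies \eqref{cone},
\eqref{lin}, and \eqref{asym} with $b_\pm=0$ for all sufficiently negative $t$.
\end{lem}

\begin{proof}
Write $U_\pm=U_{a,c_\pm}(\pm x+c_\pm t)$, and let $Z$ be the sum of the
potentials of these two waves. Set $\zeta=a+Z_{xx}=U_++U_--a$. If $a=0$, the
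two supports are disjoint for very negative $t$. Then $\zeta$ is itself a
solution, and we continue it by (P4).

Let $a>0$. By \eqref{wave}, $U_{a,c}-a$ and $U_{a,c}'$ decay exponentially at
$-\infty$, and the pressure of $U_{a,c}$ has slope at most $c$. It follows that
for $t\le0$ the pressure of $\zeta$ is Lipschitz in $x$ with a uniform constant
$L$, and that
$$\mathcal E=\zeta^m-U_+^m-U_-^m+a^m$$
satisfies $|\mathcal E|\le Ce^{\kappa t}$ for some $\kappa>0$. Let $u_k\ge a$
be the solution given by (P4) with $u_k=\zeta$ at time $-k$, and set
$$G(x,t)=Z(x,-k)+\int_{-k}^t(u_k^m-a^m)\,ds-Z(x,t).$$
Then $G(\cdot,-k)=0$, $G_{xx}=u_k-\zeta$, and
$$G_t=u_k^m-\zeta^m+\mathcal E=q\,G_{xx}+\mathcal E,\qquad
0\le q\le C_k(1+|x|).$$
Since $G$ grows polynomially, the maximum principle applies as in Lemma
\ref{lem-main}. It gives $|G|\le Ce^{\kappa t}$ for $-k\le t\le0$, with $C$
independent of $k$.

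Taking second differences of $G$, we see that
$\int(1-|y|)_+(u_k-\zeta)(x+y,t)\,dy$ is uniformly bounded. The pressure of
$u_k$ is $L$-Lipschitz. Hence the $u_k$ are uniformly bounded on the cone
$|x|\le\min(c_+,c_-)|t|$, $t\le0$, and their pressures are at most $C+L|x|$ for
$t\le0$. By (P3) a subsequence converges to an ancient solution, which we
continue by (P4). The bound on $G$ passes to the limit. It shows that the
backward limit is $a$ and that $|W-Z|\le Ce^{\kappa t}$.
\end{proof}

\noindent{\em Proof of Theorem \ref{thm2}.}
Let $a$, $c_\pm$, $b_\pm$ be as in Lemma \ref{lem-asym}. After a translation in
$(x,t)$ we may assume that $b_\pm=0$. Let $\tilde u$ be the constant $a$, the
corresponding planar wave, or $u_{a,c_+,c_-}$, according to whether none, one
or both of the speeds are positive. The difference $G=W-\tilde W$ of the
potentials satisfies $\sup_x|G(x,t)|\to0$ as $t\to-\infty$. By \eqref{pot}, for
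sufficiently negative $t$,
$$G_t=q\,G_{xx},\qquad 0\le q\le C(1+|x|).$$
The maximum principle shows that $\sup_x|G|$ is nonincreasing for these times,
so $G=0$ there. Then $u=\tilde u$ by \eqref{pot} and (P1). \qed

\medskip
\noindent{\em Proof of Corollary \ref{cor}.}
In (a), condition \eqref{cone} holds for small $\delta$, and Theorem \ref{thm1}
applies. In (b), if $\beta\ge1$, then $u$ vanishes on $|x|\le\delta|t|$ for
$t\le-1$. By Theorem \ref{thm1}, $F$ is then a function of one variable, so its
zero set is unbounded, which is a contradiction.

In (c), let $a>0$ be the backward limit and let $f=u^m-a^m\ge0$. If
$f(x,t)\le1$, then \eqref{harnack} gives $a\le u\le C$ on
$B_2(x)\times(-\infty,t-1]$. The equation $\cL f=0$ is uniformly parabolic
there. The Harnack inequality of Krylov and Safonov \cite{KS} yields
$$\sup_{B_1(x)}f(\cdot,t-2)\le C_1f(x,t-1)\le C_1f(x,t),$$
with $C_1=C_1(a,m,n)>1$. By induction, $f\le C_1^jf(x_0,t)$ on $B_j(x_0)$ at
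time $t-2j$, as long as $C_1^jf(x_0,t)\le1$. Since $f(x_0,t)$ decays
exponentially, for very negative $t$ we may take $j=\lfloor\alpha|t|\rfloor$
with a fixed $\alpha>0$. By monotonicity, $f\le1$ on $B_j(x_0)$ at time
$(1+2\alpha)t$. This gives \eqref{cone}, and Theorem \ref{thm1} applies. \qed

\end{document}
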